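# Poles of Harish-Chandra's μ-function and discrete Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heiermann attached a discrete Langlands parameter to every square integrable representation of a $p$-adic group, assuming that cuspidal representations have parameters which account for the poles of Harish-Chandra's $\mu$-function. We remove this assumption, for all connected reductive groups over all non-archimedean local fields. The semisimple parameter of Fargues and Scholze determines the order of $\mu$ at every cuspidal representation. For a square integrable representation it comes from a unique discrete parameter. Langlands' formula for $\mu$ in terms of $\gamma$-factors follows, up to a positive constant.

Fix a non-archimedean local field $F$, with residue field of order $q$, and a connected reductive $F$-group $G$. Consider a parabolic subgroup $P$ with Levi factor $M$ and an irreducible cuspidal representation $\sigma$ of $M$. By [H1], the induced representation $i_P^G\sigma$ has a square integrable subquotient exactly when its central character is unitary and $\mu$ has a pole at $\sigma$ whose order is the parabolic rank $r$ of $M$. In [H2, 5.3], Heiermann deduced that each square integrable representation has a discrete parameter $W_F\times\mathrm{SL}_2(\mathbb C)\to{}^LG$. His theorem rests on a hypothesis (LM), which asks that $\sigma$ already have a discrete parameter and that this parameter predict the poles of $\mu$. Our purpose is to obtain the conclusion without any hypothesis.

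More precisely, let $\varphi_\sigma:W_F\to{}^LM\subset{}^LG$ be the semisimple parameter of [FS]. Let Frobenius act on the inertia invariants in the Lie algebra of $\widehat G_{\rm ad}$, and let $d(\varphi_\sigma)$ be the multiplicity of the eigenvalue $1$ minus that of the eigenvalue $q$. Counting zeros positively, we prove that

$$\operatorname{ord}_\sigma\mu+r=d(\varphi_\sigma).$$

For $M=G$, this says that the parameter of a cuspidal representation is $q$-distinguished in the sense of [H2, 3.5]. In general it shows that $i_P^G\sigma$ has a square integrable subquotient if and only if $\varphi_\sigma$ is the semisimplification of a discrete parameter of $G$. Every irreducible representation thereby receives a parameter on $W_F\times\mathrm{SL}_2(\mathbb C)$, and this parameter detects temperedness and square integrability.

The closest earlier results valid for all groups are in positive characteristic and are proved globally. Gan and Lomelí [GL, §6] express $\mu$ there by Galois-theoretic $\gamma$-factors. Gan, Harris and Sawin [GHS], with an appendix by Beuzart-Plessis, show for $p>3$ that the Genestier–Lafforgue parameter of a square integrable representation comes from a tempered parameter. They leave open whether it is discrete. (The Genestier–Lafforgue and Fargues–Scholze parameters agree by [LH].) In characteristic zero, Shahidi [Sh] expresses $\mu$ for generic $\sigma$ by his own local factors, and Cotner and Feng [CF] study the Fargues–Scholze parameters of Yu's cuspidal representations. Compatibility of parameters with $\mu$ is a hypothesis in [HSX]. We need no condition on $G$, $\sigma$, $p$ or the characteristic of $F$.

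We do not, however, determine the constant in Langlands' formula. Nor do we describe the $L$-packets or prove that every discrete parameter occurs.

The proof is local. Vector fields on the stack of parameters give derivations of the Hecke algebra, and the linear form $h\mapsto h(1)$ satisfies a formula of integration by parts for them. Applied to an Euler vector field, this formula is the identity above. The derivations come from a class of degree two which, for algebraic curves, belongs to the derived Satake equivalence [BF]. The idea that such classes make the Hochschild cochains of the stack of parameters act on automorphic sheaves comes from the geometric Langlands program [AG], [Be]. For algebraic curves, related commutation relations appear in [LW] and [Li], and Atiyah classes are used in [CW].

The plan is as follows. Paragraph **0** fixes notation, and paragraph **1** recalls the geometric setting. In paragraph **2** we construct the class of degree two and compute its commutator with Hecke operators. Paragraph **3** is devoted to the trace $h\mapsto h(1)$, and paragraph **4** to integration by parts. The main results are in paragraph **5**.

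**0. Notation and preliminaries:** A reductive $F$-group and its group of points are denoted by the same letter.

**0.1** Let $I_F\subset W_F$ be the inertia group and $Fr$ a geometric Frobenius. Let $v:W_F\to\mathbb Z$ be the unramified homomorphism with $v(Fr)=1$, and put $|w|=q^{-v(w)}$. We write ${}^LG=\widehat G\rtimes Q$ with $Q$ finite, $\mathfrak g$ for the Lie algebra of $\widehat G_{\rm ad}$, and $A_G$ for the maximal split central torus.

A parameter $\psi:W_F\times\mathrm{SL}_2(\mathbb C)\to{}^LG$ is *discrete* if $\psi(W_F)$ is bounded and the image of $\psi$ lies in no proper Levi subgroup. The second condition means that $\psi$ has no invariants in $\mathfrak g$. Put

$$\psi^{ss}(w)=\psi\big(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\big).$$

For a semisimple parameter $\varphi:W_F\to{}^LG$, put

$$d(\varphi)=d_G(\varphi)=\dim(\mathfrak g^{I_F})^{Fr=1}-\dim(\mathfrak g^{I_F})^{Fr=q}.$$

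By the Killing form, $q$ may be replaced here by $q^{-1}$.

**0.2** Let $\sigma$ be an irreducible cuspidal or square integrable representation of $M$. Then $\chi\mapsto\mu(\sigma\otimes\chi)$ is a non-zero rational function on the torus $\mathfrak X(M)$ of unramified characters. Up to a positive constant, it is the inverse of the composite of the two standard intertwining operators between $P$ and its opposite. It is Weyl invariant, and non-negative at unitary points [W].

For a rational function $a/b$ on a torus, the *order* at $1$ is the degree of the lowest Taylor term of $a$ minus that of $b$. This defines $\operatorname{ord}_\sigma\mu$, with the sign opposite to that of [H2]. Put $r=\dim A_M-\dim A_G$.

**Theorem** ([H1]; see [H2, 0.7])**:** *For $\sigma$ cuspidal, $i_P^G\sigma$ has a square integrable subquotient if and only if $\operatorname{ord}_\sigma\mu=-r$ and $A_G$ acts on $\sigma$ by a unitary character.*

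**0.3** Fargues and Scholze construct a homomorphism from the ring of invariant functions on the space of parameters to the Bernstein centre. It attaches a semisimple parameter $\varphi_\pi$ to each irreducible representation $\pi$. This is compatible with twists, central characters, normalized parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups [FS, I.9.6].

The construction uses a prime $\ell\ne p$. For large $\ell$ it is integral and commutes with reduction modulo $\ell$, as does the formation of the ring of invariant functions [FS, VIII.3, IX.5]. By [Sc, Theorems 1.1 and 1.2], the homomorphism is defined over $\mathbb Q(\sqrt p)$ and is independent of $\ell$.

**1.** Until the end of paragraph **4**, $G$ is semisimple and simply connected, so that $\widehat G$ is adjoint. Except in **4.4**, the coefficient field is $\Lambda=\overline{\mathbb F}_\ell$, with $\ell$ larger than a bound depending on $G$ and $q$. Derived categories are stable $\infty$-categories, and we use the six operations of [GHW].

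**1.1** Let $Y=\mathrm{Bun}_G$ and $B=\mathrm{Div}^1$, over $\overline{\mathbb F}_q$. The stack $Y$ is connected, its diagonal is separated, and its dualizing complex is isomorphic to $\Lambda$ ([FS, IV.1], [HI, Proposition 1.1]). We fix such an isomorphism. By the Künneth formula and the self-duality of $D(Y)$ [FS, V.3, V.5], the category $D(Y\times Y)$ with its convolution $*$ is the category of colimit-preserving endofunctors of $D(Y)$.

The diamond $B$ is proper and cohomologically smooth of dimension one. For a finite set $I$, continuously $W_F^I$-equivariant sheaves on a v-stack embed fully faithfully in sheaves on its product with $B^I$ [FS, IV.7].

Let $k:\mathrm{Hck}^I\to Y\times Y\times B^I$ be the Hecke stack. Sheaves with bounded support on it form a monoidal category under convolution, and $k_!$ is monoidal. The unit is $1=e_*\Lambda$, where $e$ is the closed immersion of trivial modifications.

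Geometric Satake [FS, VI] gives exact monoidal functors $V\mapsto S_V$ on $\operatorname{Rep}({}^LG^I)$. They are linear over $\operatorname{Rep}(Q^I)$ and compatible with maps of finite sets. The $S_V$ are universally locally acyclic and perverse relative to $Y\times B^I$. The kernels $T_V=k_!S_V$ are $W_F^I$-equivariant, by [FS, IX.2] applied to $G\times G$.

**1.2 Lemma:** *(i) There are no negative Ext groups between relatively perverse sheaves, and $\operatorname{Hom}(S_V,S_{V'})=\operatorname{Hom}(V,V')$.*

*(ii) For one leg, the space of maps $1\to S_{\mathfrak g^\vee}(1)[2]$ is discrete.*

*Proof:* The first assertion follows from [FS, VI.7] by descent. Given $S_V\to S_{V'}$, take total cohomology along the fibres over $Y\times B^I$. This functor is faithful. Since $Y$ is connected, it yields a $Q^I$-equivariant linear map $V\to V'$. Geometric Satake at a geometric point with distinct legs shows that this map is $\widehat G^I$-equivariant.

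For (ii), duality identifies the space with that of maps $e^*S_{\mathfrak g}\to\Lambda(1)[2]$. The geometric stalks of $e^*S_{\mathfrak g}$ lie in degrees $\le0$. They vanish in degrees $0$ and $-1$, because $\operatorname{Ext}^i_{\widehat G}(\mathfrak g,\Lambda)=0$ for $i=0,1$ and $\ell$ large. ∎

**1.3** We distinguish a leg with index $0$. The twist $(1)$ always refers to the roots of unity in the untilt at that leg. Let $D_0,D_1$ be the universal divisors over $B^2$. The canonical section of $\mathcal O(D_1)|_{D_0}$ vanishes exactly on the diagonal $\Delta$. Kummer theory therefore gives a class $\mathrm{cl}\in H^2_\Delta(B^2,\Lambda(1))$.

This class generates the rank one local system $\Delta^!\Lambda(1)[2]$. To see this, fix $D_0$ and pull back along the $F^\times$-torsor $\mathcal{BC}(\mathcal O(1))\setminus\{0\}\to B$. The section becomes the evaluation map $\mathcal{BC}(\mathcal O(1))\to\mathbb A^1$, which is an $F$-torsor [FS, II.2]. As $F$ is locally pro-$p$, the pullback of the class of the origin is non-zero near every zero.

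It follows that $\mathrm{pr}^!=\mathrm{pr}^*(1)[2]$ for the projection $\mathrm{pr}$ forgetting the leg $0$. Moreover, if $A'$ is universally locally acyclic over $B^2$, maps $A\to A'(1)[2]$ with support in $\Delta$ correspond to maps $\rho:A|_\Delta\to A'|_\Delta$. We denote the map corresponding to $\rho$ by $[\rho]$. Its restriction to $\Delta$ is $\mathrm{cl}|_\Delta\cdot\rho$, naturally in $\rho$.

**1.4** Fix an open subgroup $W_+$ of wild inertia, normal in $W_F$ and with trivial image in $Q$. Let $W\subset W_F/W_+$ be the usual dense discrete subgroup, in which tame inertia is replaced by $\mathbb Z[1/p]$. For compact objects on which $W_+$ acts trivially, restriction from $W_F$ to $W$ is fully faithful [FS, IX.5]; we use this tacitly.

The scheme $Z=Z^1(W,\widehat G)$ is an affine flat local complete intersection over $\mathbb Z[1/p]$ [DHKM]. The stack $X=Z_\Lambda/\widehat G$ has tangent complex $T_X=R\Gamma(W,\mathfrak g)[1]$ [FS, VIII.2]. Each $V\in\operatorname{Rep}({}^LG^I)$ defines a $W^I$-equivariant vector bundle $\underline V$ on $X$.

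The subgroup $W_+$ determines a direct factor $\mathcal C$ of $D(Y)$. Both $\mathcal C$ and its complement are stable under the $T_V$. Let $\mathcal E$ be the category of endofunctors of $\mathcal C$; kernels will always be projected to this factor. The spectral action [FS, X] is a monoidal functor

$$\Phi:\operatorname{Perf}(X)\to\mathcal E,\qquad\Phi(\underline V)=T_V.$$

We also use the presentation from which $\Phi$ is constructed [FS, VIII.5, X.1, X.3]: $\operatorname{Perf}(X)$ is the colimit of the categories $\operatorname{Perf}(*/\widehat G^I)$, indexed by finite sets $I$ mapping to the classifying space of $W$. This colimit is sifted, so it is also the colimit of the underlying stable categories. We obtain the following principle.

(1.4.1) *Let $\mathcal D$ be an idempotent complete $\Lambda$-linear stable category. Exact linear functors $\operatorname{Perf}(X)\to\mathcal D$ are equivalent to families of exact $\operatorname{Rep}(Q^I)$-linear functors from $\operatorname{Rep}({}^LG^I)$ to $W^I$-equivariant objects of $\mathcal D$, compatible with maps of finite sets. The same holds for natural transformations and their homotopies.*

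**1.5** An open subgroup of inertia acts trivially on $\underline V$. We may therefore regard $\underline V$ as an object of $\operatorname{Ind}\operatorname{Perf}(X)\otimes D(B^I)$. The functor induced by $\Phi$ commutes with pullback and proper pushforward in the variables from $B$.

Restriction to the diagonals on which the leg $0$ meets a leg $i\in I$, followed by the action of $\mathfrak g^I$, gives

$$\mathrm{pr}_!\,\underline{\mathfrak g\boxtimes V}\longrightarrow\underline{\mathfrak g^I\otimes V}\xrightarrow{\ \mathrm{act}\ }\underline V.\tag{1-5-1}$$

This is natural in $(I,V)$. For $I\to I'$, the middle terms are related by the diagonal map $\mathfrak g^{I'}\to\mathfrak g^I$.

The left side is $T_X[-1]\otimes\underline V$, and the first arrow comes from the differential of the evaluation map $X\to */\widehat G^I$. The Atiyah class on $*/\widehat G^I$ is the action of the Lie algebra, and Atiyah classes are functorial under pullback. Thus (1-5-1) corresponds by (1.4.1) to the Atiyah class $T_X[-1]\otimes K\to K$, for $K\in\operatorname{Perf}(X)$. We denote its $W$-equivariant transpose by

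$$\mathrm{at}_K:\underline{\mathfrak g}\otimes K\to K(1)[2].$$

It is canonically zero for $K=1$. For $V\in\operatorname{Rep}({}^LG)$ we have $\mathrm{at}_{\underline V}=[\mathrm{act}]$.

**2.** We now show that the Atiyah class becomes a commutator in $\mathcal E$.

**2.1** Let $\beta:S_U\to S_{U'}(1)[2]$ be a morphism on $\mathrm{Hck}^{\{0\}}$. For $V\in\operatorname{Rep}({}^LG^I)$, fusion identifies both $S_U*S_V$ and $S_V*S_U$ with $S_{U\boxtimes V}$. Put

$$\delta^\beta_V=\beta*S_V-S_V*\beta:\ S_{U\boxtimes V}\to S_{U'\boxtimes V}(1)[2].$$

Let $\Delta_I$ be the locus where the leg $0$ meets another leg. Outside $\Delta_I$, both terms are the exterior product of $\beta$ with $S_V$. So $\delta^\beta_V$ is canonically a map with support in $\Delta_I$.

If $I$ has one element, **1.2** and **1.3** give $\delta^\beta_V=[\rho_V]$ for a unique equivariant map $\rho_V:U\otimes V\to U'\otimes V$. The identity

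$$\delta^\beta_{V\otimes V'}=\delta^\beta_V*S_{V'}+S_V*\delta^\beta_{V'}$$

shows that each matrix coefficient of $\rho$ with respect to $U,U'$ is a derivation of the fibre functor of $\operatorname{Rep}({}^LG)$. By Tannaka duality, $\rho$ is the action of an element

$$\rho^\beta\in(\operatorname{Hom}(U,U')\otimes\mathfrak g)^{{}^LG}.$$

Its formation commutes with composing $\beta$ with morphisms of representations, and with convolving $\beta$ with a Satake sheaf at the leg $0$.

**2.2 Proposition:** *There is a morphism $\alpha:S_{\mathfrak g}\to1(1)[2]$ such that $\delta^\alpha_V=[\mathrm{act}]$ for all $V\in\operatorname{Rep}({}^LG)$.*

*Proof:* Let $\theta$ run through the highest roots of the absolutely simple factors of $G$. Let $U$ be a representation of ${}^LG$ whose restriction to $\widehat G$ is the sum of the irreducible representations $U_\theta$ of highest weights $\theta^\vee$. The support of $S_U$ is the union of the unit section and the Schubert cells of the $\theta^\vee$.

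Every positive root other than $\theta$ pairs with $\theta^\vee$ to $0$ or $1$. Hence each of these cells is a torsor under a line bundle over a partial flag variety [FS, VI.2]. The flag varieties are proper, so the Thom classes of these torsors extend by zero across the unit section. Their sum is a canonical class $\kappa$ of degree two, with coefficients in $\Lambda(1)$, on the support of $S_U$. Cup product gives $\kappa:S_U\to S_U(1)[2]$.

We compute $\rho^\kappa_U$ on the highest weight line of $U_\theta\otimes U_\theta$. Work étale locally near the diagonal of $B^2$. Then $G$ has a split maximal torus on the formal neighbourhood of $D_0+D_1$. Modify the trivial bundle by $\theta^\vee$ at $D_0$ and by $\theta^\vee$ at $D_1$. This is a section of the open Schubert stratum, over which both convolution maps are isomorphisms.

Along this section, the two terms of $\delta^\kappa$ are the Euler classes of two line bundles on $D_0$. Up to a common twist, they are attached by $\pm\theta$ to the trivial torus torsor and to its modification at $D_1$. They differ by $\mathcal O(\pm2D_1)|_{D_0}$, with its canonical trivialization outside $\Delta$. The difference of the Euler classes, with supports, is therefore $\pm2\,\mathrm{cl}$. Thus $\rho^\kappa_U$ acts on the highest weight line by $\pm2\ne0$.

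Consequently the map $U\otimes U^\vee\to\mathfrak g$ defined by $\rho^\kappa$ has a non-zero component in each simple factor. For large $\ell$ it is surjective and has an equivariant section $s$. Take $\alpha=\mathrm{ev}\circ(\kappa*S_{U^\vee})\circ s$. ∎

**2.3** Write $\alpha$ also for $k_!\alpha$. For $K\in\operatorname{Perf}(X)$, the symmetry of $\operatorname{Perf}(X)$ allows us to form

$$\delta^\alpha_K=\alpha*\Phi K-\Phi K*\alpha:\ \Phi(\underline{\mathfrak g}\otimes K)\to\Phi K(1)[2].$$

**Theorem:** *There is a $W$-equivariant homotopy $\delta^\alpha\simeq\Phi(\mathrm{at})$ of natural transformations, compatible with the trivializations at $K=1$. For $K=\underline V$ with its $W$-action, $V\in\operatorname{Rep}({}^LG)$, it is the image under $k_!$ of a homotopy $\delta^\alpha_V\simeq[\mathrm{act}]$.*

*Proof:* By (1.4.1), we must compare two maps $\mathrm{pr}_!T_{\mathfrak g\boxtimes V}\to T_V$, naturally in $(I,V)$. Both factor naturally through restriction to $\Delta_I$: the first by **2.1**, the second by (1-5-1).

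Over $\Delta_I$, the stack $\mathrm{Hck}^{\{0\}\sqcup I}$ is the base change of $\mathrm{Hck}^I$ along the proper map $f:\Delta_I\to B^I$, whose fibres are finite. Our two maps are thus the images under $k_!$ of two natural maps on $\mathrm{Hck}^I$,

$$f_!\big(S_{\mathfrak g\boxtimes V}|_{\Delta_I}\big)\rightrightarrows S_V.$$

On each geometric fibre the source is a finite sum of Satake sheaves. So source and target are relatively perverse, and remain so after any change of $I$. By **1.2**, all the mapping spaces involved are discrete. It is therefore enough to prove that the two maps are equal for each $(I,V)$. The homotopies are then unique, and automatically coherent.

If $V$ is an exterior tensor product, $\delta^\alpha_V$ is the sum of the commutators with its factors, and equality follows from **2.2**. An arbitrary $V$ embeds in an exterior tensor product, by means of the regular representation. This induces a monomorphism of relatively perverse sheaves, and the general case follows by naturality. ∎

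**3.** In this paragraph we extend the linear form $h\mapsto h(1)$ to $Y$ and study its behaviour under duality.

**3.1** For a kernel $K$, put $\operatorname{Tr}(K)=R\Gamma_c(Y,\Delta_Y^*K)$. This is the categorical trace of the corresponding endofunctor. Exchanging the two factors of $Y\times Y$ gives the cyclic isomorphism $\operatorname{Tr}(K*K')\simeq\operatorname{Tr}(K'*K)$.

For $A$ compact, a map $A\to KA$ has a class in $\operatorname{Tr}(K)$. If $A,A'$ are compact, $f:A\to KA'$ and $g:A'\to K'A$, the cyclic isomorphism exchanges the classes of $K(g)f$ and $K'(f)g$.

The complex $\operatorname{Tr}(1)$ is the compactly supported cohomology of the inertia stack of $Y$. The unit section of that stack is closed. Restriction to it, followed by the trace map of $Y$, gives

$$\tau:\operatorname{Tr}(1)\to R\Gamma_c(Y,\Lambda)\to\Lambda.$$

Let $J\subset G$ be an open pro-$p$ subgroup. Let $\Pi$ be the extension by zero of $\text{c-Ind}_J^G\Lambda$ from the open substack $*/G$. Then $\operatorname{End}(\Pi)$ is the Hecke algebra $\mathcal H(G,J)$.

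Over this open substack, $H^0\operatorname{Tr}(1)$ is the space of coinvariants of $C_c^\infty(G)$ under conjugation. Restriction to the unit section is evaluation at $1$. Hence $\tau(h)$ is a fixed non-zero multiple of $h(1)$, for $h\in\mathcal H(G,J)$.

**3.2** *Definition:* A *balanced* object is an object $K\in\mathcal E$ having duals on both sides, together with an identification of the two duals with one object $K'$ and a homotopy between the two maps

$$\operatorname{Tr}(K'*K)\simeq\operatorname{Tr}(K*K')\rightrightarrows\operatorname{Tr}(1)\xrightarrow{\tau}\Lambda$$

given by the two evaluations.

Let $K^\dagger$ represent the functor $L\mapsto\operatorname{Hom}(\operatorname{Tr}(L*K),\Lambda)$. Each dual of $K$ maps naturally to $K^\dagger$, and a balancing is an isomorphism of the two duals over $K^\dagger$. These three functors of $K$ are exact. So balanced objects form a stable category $\mathcal P$, with an exact forgetful functor to $\mathcal E$. A morphism in $\mathcal P$ includes a homotopy between its left and right transposes.

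**3.3 Proposition:** *The functor $\Phi$ lifts to $\mathcal P$, the two duals of $\Phi K$ being identified with $\Phi(K^\vee)$ by the symmetry of $\operatorname{Perf}(X)$. The morphism $\alpha$ lifts to a $W$-equivariant morphism in $\mathcal P$. The homotopy between its two transposes comes from $\mathrm{Hck}^{\{0\}}$.*

*Proof:* Work relative to $B^I$. For a sheaf $A$ on $\mathrm{Hck}^I$, the complex $\operatorname{Tr}(k_!A)$ is the compactly supported cohomology of $A$ on the stack of modifications from a bundle to itself. The identity modifications form a closed substack. Restriction gives

$$\operatorname{Tr}(k_!A)\to t(A):=R\Gamma_c(Y,e^*A).\tag{3-3-1}$$

For $A*A'$, the left side is computed on pairs of modifications going from one bundle to another and back. The right side is computed on the closed substack where the two modifications are inverse to each other. Exchanging them preserves this substack. So $t$ also has cyclic isomorphisms, and (3-3-1) respects them.

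Since the dualizing complex of $Y$ is $\Lambda$, we have $\operatorname{Hom}(t(A),\Lambda)=\operatorname{Hom}(A,1)$. The linear form attached to $a:A\to1$, composed with (3-3-1), is $\tau\circ\operatorname{Tr}(k_!a)$. The cyclic isomorphisms of $t$ now give

$$\operatorname{Hom}(A'*A,1)\simeq\operatorname{Hom}(A*A',1).\tag{3-3-2}$$

If $A$ has both duals, (3-3-2) identifies them, and (3-3-1) makes $k_!A$ balanced. This construction is natural in $A$ and $I$, and linear over local systems on $B^I$. It applies to the stable subcategory generated by the Satake sheaves and their twists, in particular to $\alpha$.

Compare the resulting identification of the duals of $S_V$ with the one coming from $\operatorname{Rep}({}^LG^I)$. By **1.2**, they differ by a natural automorphism $c_V$ of $V$. Cyclic permutations of three modifications compose as the permutations do, so (3-3-2) is a pivotal structure in the sense of [BD]. By [BD, §5], $c$ is therefore a tensor automorphism. It is trivial on $\operatorname{Rep}(Q^I)$, so it is given by a central element of $\widehat G^I$. As $\widehat G$ is adjoint, $c=1$.

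The two identifications thus agree, coherently by **1.2**. We conclude by (1.4.1) with $\mathcal D=\mathcal P$. ∎

**3.4** Let $\beta:1\to1[1]$ be a morphism in $\mathcal P$. The unit constraints identify both of its transposes with $\beta$. The homotopy between them which is part of $\beta$ therefore defines an element $z\in\operatorname{End}(1)$.

The class $\beta$ also defines an invertible deformation $\Theta$ of the identity functor over $\Lambda[\varepsilon]$, $\varepsilon^2=0$. Conjugation by $\Theta$ gives a derivation of $\operatorname{End}(1)$.

**Lemma:** *Suppose $\Pi\in\mathcal C$. There is a derivation $\partial$ of $\operatorname{End}(\Pi)$, compatible with this derivation of $\operatorname{End}(1)$, such that $\tau(\partial h)=\pm\tau(zh)$ for all $h$.*

Here and in paragraph **4**, the signs $\pm$ depend only on conventions, and not on $G$.

*Proof:* As $\operatorname{Ext}^1(\Pi,\Pi)=0$, the identity lifts to an isomorphism $f:\Pi[\varepsilon]\to\Theta\,\Pi[\varepsilon]$. Define $\partial$ by

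$$f^{-1}\Theta(h)f=h+\varepsilon\,\partial h.$$

Let $K$ and $K'$ be the objects of $\mathcal E$ underlying $\Theta$ and $\Theta^{-1}$. Composition of functors, followed by taking the coefficient of $\varepsilon$, makes $K'$ both a left and a right dual of $K$. This identification of the duals corresponds to the homotopy given by the unit constraints. Indeed, their difference would be a universal operation of degree $-1$, linear in $\beta$, on the $E_2$-algebra of endomorphisms of the unit. There is no such operation, since the space of unary operations of $E_2$ is contractible.

On the other hand, $K$ is the extension of $1$ by $1$ classified by $\beta$, so it is balanced. By the definition of $z$, its balancing differs from the preceding identification by $1\pm\varepsilon z$.

Apply **3.1** and **3.2** to $f$ and $g=\Theta^{-1}(f)^{-1}h$. We find that the coefficients of $\varepsilon$ in

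$$\Theta(g)f=h+\varepsilon\,\partial h\qquad\text{and}\qquad(1\pm\varepsilon z)\,\Theta^{-1}(f)g=h\pm\varepsilon zh$$

have the same image under $\tau$. ∎

**4.** We now combine the two preceding paragraphs. Fix a $W$-invariant section $x$ of $\underline{\mathfrak g}$ on $X$. The cocycle $w\mapsto v(w)x$ defines a vector field $\xi=v\cup x$ on $X$. Let $\lambda:R\Gamma(W,\Lambda(1))\to\Lambda[-1]$ be cup product with $v$ followed by the trace of local duality.

**4.1** Let $\delta$ be either $\mathrm{at}$ or $\delta^\alpha$. Evaluate it on $\underline{\mathfrak g}^\vee$ and restrict the two actions of $W$ to the diagonal. We obtain an equivariant map

$$c(\delta)=\delta_{\underline{\mathfrak g}^\vee}\circ\mathrm{coev}:1\to\underline{\mathfrak g}^\vee(1)[2],$$

where $\Phi$ is understood in the second case. Naturality of $\delta$ for $x^\vee:\underline{\mathfrak g}^\vee\to1$ gives

$$x^\vee\circ c(\delta)\simeq\delta_1\circ x\simeq0.\tag{4-1-1}$$

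A nullhomotopy $\nu$ of $c(\delta)$ gives a second trivialization of the left side. The difference of the two lies in $\operatorname{Ext}^1_W(1,1(1))$. Let $z(\delta,\nu)\in\operatorname{End}(1)$ be its image under $\lambda$.

By **1.3** and **1.5**, $c(\mathrm{at})$ is the product of $\mathrm{cl}|_\Delta$ with $\mathrm{act}\circ\mathrm{coev}:1\to\mathfrak g^\vee$. The latter is zero in $\operatorname{Rep}({}^LG)$, as $\mathfrak g^\vee$ has no invariants. This gives a nullhomotopy $\nu_0$. Put

$$u=z(\mathrm{at},\nu_0)\in\mathcal O(X).$$

**4.2 Lemma:** *Suppose that $x$ vanishes at $\varphi\in Z(\Lambda)$. Then $u(\varphi)=\pm\operatorname{str}(d_\varphi\xi)$, where $d_\varphi\xi$ is the linearization of $\xi$ on the tangent complex $T_{X,\varphi}$ and $\operatorname{str}$ is the alternating trace.*

*Proof:* Pull everything back to $\varphi$. The map $x^\vee$ becomes zero, in a discrete mapping space. Hence $x^\vee\circ\nu_0$ is the trivialization induced by the vanishing of $x^\vee$.

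Before restriction to the diagonal, the map $x^\vee\circ\mathrm{at}_{\underline{\mathfrak g}^\vee}$ already has two trivializations at $\varphi$, one by naturality and one by the vanishing of $x$. Their difference is a class

$$b\in H^1(W\times W,\mathfrak g^\vee(1)\boxtimes\mathfrak g).$$

We obtain $u(\varphi)$ from $b$ by restricting to the diagonal, contracting, and applying $\lambda$.

For a section of a perfect complex vanishing at a point, this difference of trivializations of the Atiyah class is the derivative of the section. Indeed, in local frames the Atiyah class and its naturality homotopies are obtained by differentiating the matrices of the differentials and of the morphisms. Thus local duality identifies $b$ with $\pm d_\varphi x:T_{X,\varphi}\to R\Gamma(W,\mathfrak g)$.

Cup product with $v$ in the second variable turns this into $\pm d_\varphi\xi$. Finally, restriction to the diagonal, contraction and trace together form the duality pairing. This pairing sends an endomorphism to its alternating trace. ∎

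**4.3 Theorem:** *Suppose $\Pi\in\mathcal C$, and let $\mathcal O(X)$ act on $\mathcal H=\mathcal H(G,J)$ through $\Phi$. There are a derivation $\partial$ of $\mathcal H$ and a function $u\in\mathcal O(X)$ such that*

*a) $\partial f=\xi(f)$ in $\mathcal H$, for all $f\in\mathcal O(X)$;*

*b) $(\partial h+uh)(1)=0$ for all $h\in\mathcal H$;*

*c) $u(\varphi)=\varsigma\operatorname{str}(d_\varphi\xi)$ at every zero $\varphi$ of $x$, where $\varsigma=\pm1$ is independent of $G$ and $x$.*

*Proof:* By **3.3**, $\beta=\lambda(\alpha\circ\Phi x):1\to1[1]$ is a morphism in $\mathcal P$. Let $z$ and $\partial$ be attached to it by **3.4**.

By **2.3**, the commutator of $\beta$ with $\Phi K$ is, naturally in $K$, the Atiyah class contracted with $\pm\xi$. Applying this naturality to $f:1\to1$ gives $\partial f=\pm\xi(f)$.

The two transposes of $\alpha$ are $(\alpha*1)\circ\mathrm{coev}$ and $(1*\alpha)\circ\mathrm{coev}$. Their difference is $c(\delta^\alpha)$. The homotopy between them given by **3.3** is thus a nullhomotopy $\nu_1$ of $c(\delta^\alpha)$. The homotopy attached to $\Phi x$ is the one coming from $\operatorname{Perf}(X)$, and the homotopy given by the unit constraints is the trivialization of $\delta^\alpha_1$. These two make up (4-1-1). Hence $z=\pm z(\delta^\alpha,\nu_1)$.

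Transport $\Phi(\nu_0)$ along the homotopy of **2.3**. This gives a second nullhomotopy $\nu_2$ of $c(\delta^\alpha)$, with $z(\delta^\alpha,\nu_2)=\Phi(u)$.

Both $\nu_1$ and $\nu_2$ come from nullhomotopies of the same map $1\to S_{\mathfrak g^\vee}(1)[2]$ on the Hecke stack. For $\nu_1$ this is part of **3.3**. For $\nu_2$ it follows from the last assertion of **2.3**, since $\nu_0$ uses only the formula $[\rho]|_\Delta=\mathrm{cl}|_\Delta\cdot\rho$ and an identity in $\operatorname{Rep}({}^LG)$. By **1.2** (ii), these nullhomotopies agree.

Therefore $z=\pm\Phi(u)$. After changing the signs of $\partial$ and $u$ if necessary, the theorem follows from **3.1**, **3.4** and **4.2**. ∎

**4.4** It remains to construct a suitable section $x$. We do this over $\mathbb C$. Let $\varphi\in Z(\mathbb C)$ be semisimple. Let $\mathfrak m$ be the corresponding maximal ideal of $\mathcal O(Z_{\mathbb C})^{\widehat G}$, and $\widehat{\mathcal O}$ the completion at $\mathfrak m$. Put $\mathfrak s=\mathfrak g^{\varphi(W)}$.

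**Proposition:** *For each $N\ge2$ there is a $W$-invariant section $x$ of $\underline{\mathfrak g}$ on $Z_{\mathbb C}/\widehat G$ such that*

$$x\big(\varphi\cdot\exp(y)^v\big)=y+O(y^N)\qquad(y\in\mathfrak s)$$

*and $\operatorname{str}(d_\varphi\xi)=d(\varphi)$.*

*Proof:* Write the universal parameter in Weil–Deligne form $(\varphi',n)$ [FS, VIII.2]. Choose $m\ge1$ such that $Fr^m$ is trivial in $Q$ and $\varphi'(Fr^m)$ commutes with the image of $\varphi'$. Put $A=\operatorname{Ad}\varphi'(Fr^m)$.

The characteristic polynomial of $A$ has invariant coefficients. After extension of scalars to $\widehat{\mathcal O}$, Hensel's lemma decomposes $\underline{\mathfrak g}$ according to the eigenvalues $a$ of $A$ at $\varphi$. Let $A_1$ be $a^{-1}A$ on the summand indexed by $a$.

The operator $\operatorname{ad}n$ maps that summand to the one indexed by $q^{-m}a$. So $A_1$ commutes with $\operatorname{ad}n$, as well as with $\varphi'$. The series $m^{-1}\log A_1$ converges in the finite $\widehat{\mathcal O}$-algebra generated by $A_1$. Project it from $\operatorname{End}(\mathfrak g)$ to $\mathfrak g$ by the trace form. We obtain an invariant section $\widehat x$ satisfying $\widehat x(\varphi\exp(y)^v)=y$ formally.

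Invariant sections form a finite module over $\mathcal O(Z_{\mathbb C})^{\widehat G}$, whose formation commutes with flat base change. We can therefore choose an algebraic $x$ congruent to $\widehat x$ modulo $\mathfrak m^N$.

Let $\mathfrak q=(\mathfrak g^{I_F})^{Fr=q^{-1}}$. Then

$$H^0(W,\mathfrak g)=\mathfrak s,\qquad H^1(W,\mathfrak g)=\mathfrak s\oplus\mathfrak q,\qquad H^2(W,\mathfrak g)=\mathfrak q.$$

The endomorphism $d_\varphi\xi=v\cup d_\varphi x$ is zero on $H^0$, for reasons of degree. On $H^1$ it is the projection onto $\mathfrak s$, because $\widehat x$ vanishes on the parameters $(\varphi,n)$, $n\in\mathfrak q$.

For $H^2$, write the completed local ring of $Z_{\mathbb C}$ at $\varphi$ as a power series ring on $Z^1(W,\mathfrak g)$ modulo a minimal system of equations. The equations take values in $H^2$, and their quadratic part is the cup product. Lift $\xi$ to a derivation of the power series ring. It preserves the ideal of equations, so the quadratic part is equivariant for $d_\varphi\xi$.

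On $\mathfrak s\oplus\mathfrak q$ this quadratic part is a non-zero multiple of $(y,n)\mapsto[y,n]$, which has weight one. Its values span $\mathfrak q$: the logarithm of the hyperbolic part of $\varphi(Fr^m)$ lies in $\mathfrak s$ and acts on $\mathfrak q$ by a non-zero scalar. Hence $d_\varphi\xi$ is the identity on $H^2$. The alternating trace on $R\Gamma(W,\mathfrak g)[1]$ is $\dim\mathfrak s-\dim\mathfrak q=d(\varphi)$. ∎

**5.** We return to an arbitrary connected reductive group $G$ and to complex representations. A parameter of a Levi subgroup $M$ is also regarded as a parameter of $G$.

**5.1 Theorem:** *For every irreducible cuspidal representation $\sigma$ of $M$,*

$$\operatorname{ord}_\sigma\mu+r=d_G(\varphi_\sigma).$$

*In particular, $d_M(\varphi_\sigma)=0$.*

*Proof:* Let $M'$ be the inverse image of $M$ in the simply connected cover of the derived group. Let $\sigma'$ be an irreducible constituent of $\sigma|_{M'}$. Intertwining integrals commute with restriction, so $\mu(\sigma\otimes\chi)$ is a constant multiple of $\mu(\sigma'\otimes\chi|_{M'})$. The map $\mathfrak X(M)\to\mathfrak X(M')$ is a surjective homomorphism of tori, so the orders agree. The integer $d$ is unchanged by **0.3**. We may thus assume that $G$ is semisimple and simply connected.

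Put $\mathbb T=\mathfrak X(M)$, a torus of dimension $r$. Write $\varphi=\varphi_\sigma$ and $n=\operatorname{ord}_\sigma\mu+r$. We proceed in four steps.

(5.1.1) *The Plancherel formula.* By [B], we can choose an open pro-$p$ subgroup $J$ such that the representations generated by their $J$-fixed vectors form a finite product of Bernstein blocks, including that of $(M,\sigma)$. The algebra $\mathcal H=\mathcal H(G,J)$ is finite over its centre. The factor of the centre belonging to $(M,\sigma)$ is $\mathbb C[\mathbb T]^\Gamma$. Here $\Gamma$ is a finite group of transformations $\chi\mapsto\eta\,w(\chi)$, and it preserves $\mu$.

Apply the Plancherel formula [W, VIII.1.1] to $h\in\mathbb C[\mathbb T]^\Gamma$. The unitary twists of $\sigma$ contribute a non-zero constant times the integral of $h\mu$ over a translate of the maximal compact subgroup of $\mathbb T$. The other terms, finite in number, involve only the values of $h$ on proper subvarieties.

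Choose a non-zero $h_0\in\mathbb C[\mathbb T]^\Gamma$ which vanishes on these subvarieties and makes $h_0\mu$ regular. If $\operatorname{CT}$ denotes the constant term of a Laurent polynomial, there is $c\ne0$ such that

$$h(1_G)=c\operatorname{CT}(h\mu)\qquad\text{for }h\in h_0\,\mathbb C[\mathbb T]^\Gamma.\tag{5-1-1}$$

(5.1.2) *The Euler field.* Take $W_+$ in the kernel of the parameters of all irreducible representations with $J$-fixed vectors. The map $\mathbb T\to Z_{\mathbb C}/\!/\widehat G$ given by $\chi\mapsto\varphi_{\sigma\otimes\chi}$ has finite fibres. So there are invariant functions $f_1,\dots,f_r$ whose restrictions to $\mathbb T$ have non-zero Jacobian.

Choose $x$ by **4.4**, with $N$ at least two more than the order of this Jacobian at $1$. Define a rational vector field $\bar\xi$ on $\mathbb T$ by $\bar\xi(f_i|_{\mathbb T})=\xi(f_i)|_{\mathbb T}$. We replace $h_0$ by a multiple so that $h_0\bar\xi$ is regular.

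Let $y_1,\dots,y_r$ be logarithmic coordinates at $1$, and put $E=\sum y_j\,\partial/\partial y_j$. By **4.4**, $\xi(f_i)|_{\mathbb T}-E(f_i|_{\mathbb T})$ has order at least $N$. By Cramer's rule, the coefficients of $\bar\xi-E$ have order at least two. Put

$$\operatorname{div}\bar\xi=\frac{\bar\xi(\mu)}{\mu}+\sum_j\frac{\partial\,\bar\xi(y_j)}{\partial y_j},$$

a rational function on $\mathbb T$. Since $E(\mu)/\mu-\operatorname{ord}_\sigma\mu$ has positive order, we get

$$\operatorname{div}\bar\xi-n=a/b,\qquad a,b\in\mathbb C[\mathbb T],\quad\operatorname{ord}_1a>\operatorname{ord}_1b.\tag{5-1-2}$$

(5.1.3) *Reduction modulo $\ell$.* All these data are defined over a finitely generated subring $R\subset\mathbb C$ containing $p^{-1/2}$. The Hecke algebra over $\mathbb Z[1/p]$ is finitely generated, by the Cartan and Iwahori decompositions. After enlarging $R$, the algebra $\mathcal H_R$ is therefore finite over the product of the rings $R[\mathbb T]^\Gamma$ attached to its blocks.

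The centre is the kernel of the commutators with finitely many generators. By generic freeness, we may localize $R$ so that the centre equals this product after every base change. We also invert $|\Gamma|$, $c$, and a non-zero coefficient in the lowest Taylor term of each non-zero Laurent polynomial introduced above.

For every large $\ell$ there is a homomorphism $R\to\Lambda=\overline{\mathbb F}_\ell$. Then (5-1-1), (5-1-2) and the equality $\operatorname{str}(d_\varphi\xi)=d(\varphi)$ remain true over $\Lambda$. By **0.3**, $\Pi$ belongs to $\mathcal C$, and $\mathcal O(X)$ maps to $\Lambda[\mathbb T]^\Gamma$ by restriction to $\mathbb T$.

(5.1.4) *Integration by parts.* Take $\partial$ and $u$ from **4.3**. The derivation $\partial$ preserves the centre and kills its idempotents, so it acts on $\Lambda[\mathbb T]^\Gamma$. It extends uniquely to the function field of $\mathbb T$. There it agrees with $\bar\xi$ on the $f_i$, hence everywhere. In particular, $\bar\xi$ is $\Gamma$-invariant.

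For $h\in h_0^2\Lambda[\mathbb T]^\Gamma$, **4.3** b) and (5-1-1) give $\operatorname{CT}\big((\bar\xi h+uh)\mu\big)=0$. Derivatives of Laurent polynomials with respect to the $y_j$ have no constant term, so also $\operatorname{CT}\big((\bar\xi h+h\operatorname{div}\bar\xi)\mu\big)=0$.

Thus the $\Gamma$-invariant Laurent polynomial $h_0^2\mu\,(u-\operatorname{div}\bar\xi)$ is orthogonal to $\Lambda[\mathbb T]^\Gamma$ for the pairing defined by $\operatorname{CT}$. Averaging over $\Gamma$ shows that it is orthogonal to $\Lambda[\mathbb T]$, and hence zero. By (5-1-2), $(u-n)b=a$. Comparing orders gives $u(\varphi)=n$.

By **4.3** c), we have $n\equiv\varsigma\,d(\varphi)\pmod\ell$. For $\mathrm{SL}_2$ and an unramified character in general position, $n=d(\varphi)=1$; hence $\varsigma=1$. The congruence holds for all large $\ell$, so $n=d(\varphi)$.

The last assertion is the case $G=M$, in which $\mu$ is constant. ∎

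**5.2** The next lemma is essentially [H2, 3.6 and 3.7]. We include a short proof.

**Lemma:** *Let $\varphi$ be a semisimple parameter with bounded image in the dual of $A_G$. Then $d(\varphi)=0$ if and only if $\varphi=\psi^{ss}$ for a discrete parameter $\psi$. A parameter which is bounded on $W_F$ is determined up to conjugacy by its semisimplification.*

*Proof:* Apply the polar decomposition to a power of $\varphi(Fr)$ which is central in $\varphi(W_F)$. This gives a unique expression $\varphi(w)=\varphi_0(w)s^{-v(w)}$, where $\varphi_0$ is bounded and $s$ is hyperbolic and commutes with $\varphi_0$. The element $s$ lies in the connected centralizer $\mathcal G$ of $\varphi_0$, which is reductive. The integer $d(\varphi)$ is the difference of the multiplicities of $1$ and $q$ as eigenvalues of $s$ on $\mathfrak g^{\varphi_0}$.

The centralizer of $s$ in $\mathcal G$ has finitely many orbits on the $q$-eigenspace [KL]. For $n$ in the open orbit, the centralizer of $(\varphi_0,s,n)$ in $\mathfrak g$ has dimension $d(\varphi)$. By [H2, 2.5], there is a homomorphism $\phi:\mathrm{SL}_2(\mathbb C)\to\mathcal G$ attached to $n$ such that $s_0=s\,\phi(\operatorname{diag}(q^{-1/2},q^{1/2}))$ commutes with its image.

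Suppose $d(\varphi)=0$. The hyperbolic element $s_0$ centralizes $(\varphi_0,s,n)$, so it is central in ${}^LG$. The boundedness assumption then forces $s_0=1$. Thus $\psi=\varphi_0\times\phi$ is discrete and $\psi^{ss}=\varphi$.

Conversely, if $\psi$ is discrete, the $\mathrm{SL}_2$-module $\mathfrak g^{\psi(W_F)}$ has no invariants. Its weights $0$ and $2$ then have the same multiplicity, so $d(\psi^{ss})=0$.

Finally, if $\psi$ is bounded on $W_F$ and $\psi^{ss}=\varphi$, then $\psi|_{W_F}=\varphi_0$, and $s$ determines $\psi$ on the diagonal torus. Two homomorphisms $\mathrm{SL}_2(\mathbb C)\to\mathcal G$ which agree on that torus are conjugate. ∎

**5.3 Theorem:** *Let $\sigma$ be an irreducible cuspidal representation of $M$. Then $i_P^G\sigma$ has a square integrable subquotient if and only if $\varphi_\sigma$ is the semisimplification of a discrete parameter of $G$.*

*In particular, for every square integrable representation $\pi$ of $G$ there is a discrete parameter $\psi_\pi:W_F\times\mathrm{SL}_2(\mathbb C)\to{}^LG$, unique up to conjugacy, with $\psi_\pi^{ss}=\varphi_\pi$.*

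*Proof:* By **0.3**, $A_G$ acts on $\sigma$ by a unitary character exactly when $\varphi_\sigma$ has bounded image in the dual of $A_G$. By **5.1**, $\operatorname{ord}_\sigma\mu=-r$ is equivalent to $d_G(\varphi_\sigma)=0$. The first assertion now follows from **0.2** and **5.2**. For the second, take for $\sigma$ the cuspidal support of $\pi$, so that $\varphi_\pi=\varphi_\sigma$. ∎

*Remark:* (i) Write the cuspidal support of $\pi$ as $\sigma_0\otimes\chi$, with $\sigma_0$ unitary and $\chi$ positive. By the proof of **5.2**, $\psi_\pi$ and $\psi_{\sigma_0}$ have the same restriction to $W_F$. Their restrictions to the diagonal torus differ by the element dual to $\chi$. This is the form of the parameter constructed under (LM) in [H2, 5.3].

(ii) If $\pi$ is square integrable and $\varphi_\pi$ is bounded, then $\psi_\pi$ is trivial on $\mathrm{SL}_2(\mathbb C)$. So $\varphi_\pi$ lies in no proper Levi subgroup, and $\pi$ is cuspidal.

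**5.4** Let $\mathfrak n$ be the representation of ${}^LM$ on the Lie algebra of the unipotent radical of ${}^LP$. Fix a non-trivial additive character $\psi_F$ of $F$.

**Theorem:** *Let $\omega$ be a square integrable representation of $M$. There is a constant $c>0$ such that, as rational functions of $\chi\in\mathfrak X(M)$,*

$$\mu(\omega\otimes\chi)=c\;\gamma(0,\mathfrak n\circ\varphi_{\omega\otimes\chi},\psi_F)\,\gamma(0,\mathfrak n^\vee\circ\varphi_{\omega\otimes\chi},\overline\psi_F).$$

Since $\gamma$-factors depend only on the semisimplification, one may equally use the twists of $\psi_\omega$.

*Proof:* Suppose first that $\omega$ is cuspidal. The product of the two $\varepsilon$-factors is a positive constant. Up to this constant, the product of $\gamma$-factors is

$$\frac{\det(1-Fr)}{\det(1-q^{-1}Fr)},$$

computed on $(\mathfrak n\oplus\mathfrak n^\vee)^{I_F}$. Each eigenvalue of $Fr$ is a constant times a non-trivial character of $\mathfrak X(M)$. So the order of this quotient at $\chi$ is the multiplicity of the eigenvalue $1$ minus that of the eigenvalue $q$.

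Now $\mathfrak g$ is the sum of $\mathfrak n\oplus\mathfrak n^\vee$, the Lie algebra of $\widehat M_{\rm ad}$, and a central summand. On the last, $W_F$ acts through a finite group, with invariants of dimension $r$. The order in question is therefore

$$d_G(\varphi_{\omega\otimes\chi})-d_M(\varphi_{\omega\otimes\chi})-r.$$

By **5.1**, this is $\operatorname{ord}_{\omega\otimes\chi}\mu$. Hence the ratio of the two sides is a constant times a character of $\mathfrak X(M)$.

For $\chi$ unitary, $\psi_{\omega\otimes\chi}$ is bounded on $W_F$ by **5.3**. The two $\gamma$-factors are then complex conjugate. Both sides are thus non-negative on the unitary torus. This forces the character to be trivial and the constant to be positive.

In general, let $\sigma$ be the cuspidal support of $\omega$. By the product formula [W], $\mu(\omega\otimes\chi)$ is a positive multiple of $(\mu^G/\mu^M)(\sigma\otimes\chi)$. The $\gamma$-factors satisfy the same relation, and $\varphi_\omega=\varphi_\sigma$. The result follows from the cuspidal case for $G$ and for $M$. ∎

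Suppose that $M$ is maximal. Normalize the positive unramified characters $\chi_s$, $s\in\mathbb R$, trivial on $A_G$, so that they act on $\mathfrak n=\bigoplus\mathfrak n_i$ by $|\cdot|^{is}$, the indices $i$ being coprime positive integers. These indices are at most $6$.

**Corollary:** *If $\sigma$ is unitary and cuspidal and $i_P^G(\sigma\otimes\chi_s)$ is reducible, then $2is\in\mathbb Z$ for some $i$ with $\mathfrak n_i\ne0$.*

*Proof:* We may assume $s\ne0$. Then $\mu$ has a pole at $\sigma\otimes\chi_s$ [H2, 0.7]. By the theorem, $Fr$ has an eigenvalue $q^{\pm1}$ on some $\mathfrak n_i$. By **5.3**, its eigenvalues on $\mathfrak n_i$ have absolute values in $q^{\frac12\mathbb Z-is}$. ∎

**5.5** We finish by extending the construction to all irreducible representations, following the procedure of [H2, 5.5].

An irreducible representation $\pi$ is the Langlands quotient of a representation induced from $\pi'\otimes\nu$. Here $\pi'$ is a tempered representation of a Levi subgroup $M'$, and $\nu$ is a positive unramified character in the open chamber. In turn, $\pi'$ is a summand of the representation induced from a square integrable representation $\omega$ of a Levi subgroup $M\subset M'$. These data are unique up to conjugacy. Let $\psi_\pi$ be the twist of $\psi_\omega$ by the parameter of $\nu$, regarded as a parameter of $G$. It is relevant to $G$, since ${}^LM$ is a minimal Levi subgroup containing its image.

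**Theorem:** *For every irreducible smooth representation $\pi$ of $G$:*

*a) $\psi_\pi^{ss}=\varphi_\pi$;*

*b) $\pi$ is tempered if and only if $\psi_\pi(W_F)$ is bounded;*

*c) $\pi$ is square integrable if and only if $\psi_\pi$ is discrete.*

*The map $\pi\mapsto\psi_\pi$ is the only one which satisfies a) and b) and is compatible with the Langlands classification. A discrete parameter $\psi$ is in its image if and only if $\psi^{ss}$ is the Fargues–Scholze parameter of some irreducible representation of $G$.*

*Proof:* Property a) follows from **0.3** and **5.3**. The parameter $\psi_\pi$ is bounded on $W_F$ exactly when $\nu=1$, which gives b). It is discrete exactly when moreover $M=G$, which gives c).

By **5.2**, a) and b) determine the map on tempered representations. The Langlands classification then determines it everywhere.

Finally, suppose that $\psi$ is discrete and that $\psi^{ss}$ is the parameter of an irreducible representation with cuspidal support $\sigma$. By **5.3**, $i_P^G\sigma$ has a square integrable subquotient, and the parameter of this subquotient is $\psi$. The converse is a). ∎
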